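\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{subproposition}[lemma]{Proposition}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\coh}{H}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Codimension two cycles modulo $p$ in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any algebraically closed field of characteristic $p>0$, the Chow group $\CH^2$ of a smooth projective threefold can be infinite modulo $p$, and can have infinite $p$-torsion. If the field is not $\bar\F_p$, the first of these occurs even for ordinary threefolds.
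\end{abstract}
\maketitle

\section{Introduction}\label{s:int}

For a smooth projective variety $X$ over an algebraically closed field and a prime $\ell$, two basic questions are whether $\CH^2(X)/\ell$ and $\CH^2(X)[\ell]$ are finite. In characteristic zero, the first group can be infinite and the second is always finite. In this note we answer both questions when $\ell$ is the characteristic of the field: both groups can be infinite.

\subsection{The main results}\label{su:main}
Let $k$ be an algebraically closed field of characteristic $p>0$. Let $\Griff^2(X)$ be the group of codimension two cycles that are trivial in rational cohomology, taken modulo algebraic equivalence.

\begin{proposition}\label{p:tors}
For every prime $p$ there are a smooth projective surface $S/\bar\F_p$ and a power $q$ of $p$ with the following property. For every $k$ and every ordinary elliptic curve $E/k$, if $X=S_k\times E$, then the map
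$$\CH^2(X)[q]\longrightarrow \CH^2(X)/p$$
has infinite image. In particular, $\CH^2(X)/p$, $\CH^2(X)[p]$ and $\Griff^2(X)[p]$ are infinite.
\end{proposition}

The field $k=\bar\F_p$ is allowed here. For $\ell\neq p$, the group $\CH^2(X)[\ell]$ is finite by the theorem of Merkurjev and Suslin \cite{ms82,css83}. Gros and Suwa \cite{gs88a} embed the $p$-primary torsion into logarithmic de Rham--Witt cohomology, which gives the finiteness of $\CH^2(X)[p]$ for ordinary $X$. See \cite{gj02} for supersingular abelian varieties. The complex examples of infinite torsion, due to Schoen \cite{sch00} for Chow groups and to Schreieder \cite{schr25} for Griffiths groups, have codimension at least three.

By the projective bundle formula, $X\times\PP^{n-3}$ has infinite $\CH^i/p$ for $2\leq i\leq n-1$. For the other values of $i$, this group is finite on every smooth projective $n$-fold over $k$.

The cycles in Proposition \ref{p:tors} are told apart by their classes in Hodge cohomology. On an ordinary variety, the cycle classes form a finite group, so a finer invariant is needed.

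\begin{proposition}\label{p:gen}
Let $k_0\subset k$ be an algebraically closed subfield. Let $A$ be an elliptic curve over $k_0(x)$ whose $j$-invariant has degree at least $24$, and let $S/k_0$ be a smooth projective surface whose function field is a finite separable extension of that of $A$. If $E/k$ is an elliptic curve with $j_E\notin k_0$, then $\CH^2(S_k\times E)/p$ is infinite.
\end{proposition}

Write $\coh^4(X,\Z/p(2))=\coh^2_{\text{\'et}}(X,\Omega^2_{\log})$. Let $\coh^3_{\mathrm{nr}}(X,\Z/p(2))$ be the group of global sections of the Zariski sheaf associated to $U\mapsto \coh^1_{\text{\'et}}(U,\Omega^2_{\log})$.

\begin{proposition}\label{p:ord}
Suppose $k\neq\bar\F_p$.
\begin{enumerate}
\item[(a)] Let $p$ be odd and let $E_1,E_2,E_3$ be elliptic curves over $k$ with $j_{E_3}$ transcendental over $\F_p(j_{E_1},j_{E_2})$. Then $\CH^2(E_1\times E_2\times E_3)/p$ is infinite.
\item[(b)] For every $p$ there is an ordinary smooth projective threefold $X/k$ such that the cycle map
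$$\CH^2(X)/p\longrightarrow\coh^4(X,\Z/p(2))$$
has infinite kernel and $\coh^3_{\mathrm{nr}}(X,\Z/p(2))$ is infinite.
\end{enumerate}
\end{proposition}

In characteristic zero, Schoen \cite{sch02} found the first varieties with infinite $\CH^2/\ell$. Rosenschon and Srinivas \cite{rs10} treated the very general abelian threefold for almost all $\ell$, and Totaro \cite{tot16} treated it for all $\ell$. Scavia \cite{sca24} gave examples over $\bar\Q$ for almost all $\ell$. These works build on the non-divisibility method of Bloch and Esnault \cite{be96}. In characteristic $p$, Fakhruddin \cite{fak96} showed that the Griffiths group of a generic abelian threefold has infinite rank, which by itself says nothing modulo $p$. We know of no example in the literature of a threefold in characteristic $p$ with infinite $\CH^2/p$. We do not know whether Proposition \ref{p:ord}(b) holds over $\bar\F_p$.

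\subsection{Notation}\label{su:not}
For an abelian group $G$, the kernel and cokernel of multiplication by $n$ are $G[n]$ and $G/n$. Differential forms on a variety are relative to its ground field.

Let $L$ be a function field in one variable over an algebraically closed field $k_0$. For a place $w$ of $L/k_0$, let $\cO_w$ be the valuation ring and $\ord_w$ the normalized valuation. For $t\in L$, put
$$m_w(t)=\max\{0,-\ord_w t\},\qquad \deg t=\sum_w m_w(t).$$
For non-constant $t$, let $t(w)\in\PP^1(k_0)$ be its value at $w$, and let $e_w(t)$ be the ramification index of $w$ over $k_0(t)$.

Let $\omega$ be a non-zero invariant differential on an elliptic curve $E/L$. Let $\Delta(\omega)$ be the discriminant of a Weierstrass equation whose differential is $\omega$. Define
$$\ord_w\omega=\tfrac1{12}\bigl(m_w(j_E)-\ord_w\Delta(\omega)\bigr).$$
Then $\ord_w(c\omega)=\ord_w c+\ord_w\omega$ for $c\in L^*$, and
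\begin{equation}\label{e:height}
\sum_w\ord_w\omega=\frac{\deg j_E}{12}.
\end{equation}
In a finite extension of $L$, the number $\ord_w\omega$ is multiplied by the ramification index. If $E$ is semistable at $w$, the N\'eron differentials are those of order zero. If $\varphi:E'\to E$ is an isogeny of degree prime to $p$, then
\begin{equation}\label{e:isog}
\ord_w\varphi^*\omega=\ord_w\omega .
\end{equation}
Indeed, we may assume both curves semistable. Pulling back by $\varphi$ or by its dual cannot lower the order, and their composite multiplies differentials by a unit.

\subsection{The proofs}\label{su:pf}
All our cycles are graphs of maps between $E$ and members of a pencil of curves on $S$. As in Nori \cite{nor89}, isogenies supply infinitely many of them.

For Proposition \ref{p:gen}, suppose that two such cycles agree modulo $p$. A rational equivalence that expresses this gives a rational $2$-form on $S_k$ with known residues (Lemma \ref{l:res}). The use of traces of forms goes back to Mumford \cite{mum69}. We have no control over the field of definition of the equivalence, but Lemma \ref{l:int} shows that the form is integral at every place of that field. Testing divisibility on the reduction of a form is in the spirit of \cite{be96}. In Proposition \ref{p:height} we add up the local estimates by the product formula, and the degree of the unknown field cancels. Propositions \ref{p:gen} and \ref{p:ord} follow in \S\ref{su:prod} and \S\ref{su:ord}.

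Proposition \ref{p:tors} is proved in \S\ref{su:frob} and does not use \S\ref{s:loc}. Frobenius base change of a semistable pencil kills its Kodaira--Spencer map and multiplies the degree of its Hodge bundle, a device familiar from Szpiro \cite{szp79}. The resulting surface has enough regular $1$-forms to separate the fibres.

\section{Discrete valuations}\label{s:loc}

\subsection{Norms and traces}\label{su:tr}
We normalize the tame symbol and the residue along a prime divisor $C$ with local equation $\pi$ by
$$\partial_C\{\pi,u\}=u|_C,\qquad \Res_C(\dlog\pi\wedge\alpha)=\alpha|_C,$$
for a unit $u$ and a regular $1$-form $\alpha$. If $S/k$ is a smooth surface and $\xi\in K_2(k(S))/p$, then the $2$-form $\dlog\xi$ has at most simple poles, and
\begin{equation}\label{e:dlogres}
\Res_C\dlog\xi=\dlog\partial_C\xi .
\end{equation}

We recall two standard facts. First, let $h:D\to S$ be a proper morphism of normal surfaces and let $\xi\in K_2(k(D))$. Put $h_*\xi=\Nm_{k(D)/k(S)}\xi$ if $h$ is dominant, and $h_*\xi=0$ otherwise. By \cite[Proposition 4.6]{ros96}, in additive notation,
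\begin{equation}\label{e:push}
\partial_C(h_*\xi)=\sum_{h(C')=C}\Nm_{k(C')/k(C)}\partial_{C'}\xi ,
\end{equation}
where $C'$ runs through prime divisors of $D$.

Second, let $R\to R'$ be a finite flat local complete intersection homomorphism of noetherian algebras over a ring $\cO$. By \cite[\S16]{kun86}, there is a trace
\begin{equation}\label{e:trace}
\Tr:\Omega^\bullet_{R'/\cO}\longrightarrow\Omega^\bullet_{R/\cO}.
\end{equation}
It is $\Omega^\bullet_{R/\cO}$-linear and transitive, it is compatible with base change and finite products, and it satisfies $\Tr\dlog u=\dlog\Nm u$ for units $u$. This applies to any finite flat extension of regular rings, separable or not.

\begin{lemma}\label{l:norm}
Let $F'/F$ be a finite extension of fields containing $k$. Then $\dlog\circ\Nm=\Tr\circ\dlog$ on $K_2(F')$.
\end{lemma}
\begin{proof}
This is well known. Separable algebraic base change commutes with both sides and is injective on forms. So we may assume that every finite extension of $F$ has $p$-power degree. Then $F'/F$ is a tower of extensions of degree $p$, and by transitivity we may assume $[F':F]=p$. By the lemma of Bass and Tate \cite[\S7.2]{gsz06}, $K_2(F')$ is generated by the symbols $\{a,b\}$ with $a\in F^*$. Both sides send such a symbol to $\dlog a\wedge\dlog\Nm b$.
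\end{proof}

\subsection{The residues}\label{su:res}
Let $S/k$ be a smooth projective surface and $E/k$ an ordinary elliptic curve. Choose a point $\tau\in E(k)$ of order $p$ and a function $g$ with $\dv g=p(\tau)-p(0)$. Since $g$ is not a $p$th power,
\begin{equation}\label{e:omega}
\omega:=\dlog g
\end{equation}
is a non-zero regular differential on $E$. We use the same letter for its pull-backs.

Locally on $E$ we can write $g$ as a unit $u$ times a $p$th power, and $u$ is unique up to the $p$th power of a unit. Hence every morphism $V\to E$ from an integral variety defines a class $\gamma_V\in k(V)^*/p$. This class is represented by a unit near any given point of $V$, and $\dlog\gamma_V=\omega$.

For a $1$-cycle $Z=\sum n_iZ_i$ on $S\times E$ and a prime divisor $C\subset S$, put
$$r_C(Z)=\sum_{\mathrm{pr}_S(Z_i)=C} n_i\,\dlog\Nm_{k(Z_i)/k(C)}\gamma_{Z_i}\ \in\ \Omega^1_{k(C)/k}.$$
Note that $r_C(pZ)=0$. For an integral surface $D\subset S\times E$ and $f\in k(D)^*$, put
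$$\Xi(D,f)=\begin{cases}\Tr_{k(D)/k(S)}(\dlog f\wedge\omega),&\text{if $D$ dominates $S$};\\ 0,&\text{otherwise}.\end{cases}$$

\begin{lemma}\label{l:res}
The form $\Xi(D,f)$ has at most simple poles, and for every prime divisor $C\subset S$,
$$\Res_C\Xi(D,f)=r_C(\dv f).$$
\end{lemma}
\begin{proof}
Let $h:\tilde D\to S$ be the projection from the normalization of $D$, and put $\xi=\{f,\gamma_D\}\in K_2(k(D))/p$. Lemma \ref{l:norm} gives $\Xi(D,f)=\dlog h_*\xi$. At a prime divisor $C'$ of $\tilde D$, the class $\gamma_D$ is represented by a unit, so
$$\partial_{C'}\xi=\ord_{C'}(f)\cdot\gamma_{C'}.$$
Suppose $h(C')=C$, and let $Z$ be the image of $C'$ in $D$. Then $\gamma_{C'}$ is the pull-back of $\gamma_Z$, so
$$\Nm_{k(C')/k(C)}\gamma_{C'}=[k(C'):k(Z)]\cdot\Nm_{k(Z)/k(C)}\gamma_Z .$$
The cycle $\dv f$ is the push-forward of the divisor of $f$ on $\tilde D$. Therefore the lemma follows from \eqref{e:dlogres} and \eqref{e:push}.
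\end{proof}

\subsection{The integrality}\label{su:int}
Now let $L$ be a function field in one variable over $k_0$, let $k=\bar L$, and let $S$ be defined over $k_0$. For a place $w$ of $L$, let $R_w\subset L(S)$ be the local ring of $S\times_{k_0}\Spec\cO_w$ at the generic point of the special fibre. It is a discrete valuation ring whose valuation extends $\ord_w$.

The module $\Omega^2_{R_w/\cO_w}$ is free of rank one, and any non-zero rational $2$-form of $S$ over $k_0$ generates it. This defines $\ord_w$ on the rational $2$-forms of $S_L$. If $\Theta_i$ are rational $2$-forms, or rational functions, that are defined and linearly independent over $k_0$, then
\begin{equation}\label{e:gauss}
\ord_w\sum_i c_i\Theta_i=\min_i\ord_w c_i\qquad(c_i\in L).
\end{equation}

\begin{lemma}\label{l:int}
Suppose that $E$, $\omega$ and $\Xi=\Xi(D,f)$ are defined over $L$. Then at every place $w$ of $L$,
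$$\ord_w\Xi\geq\ord_w\omega .$$
\end{lemma}
\begin{proof}
We may assume that $D$ dominates $S_k$. Suppose first that $D$ and $f$ are defined over $L$ and that $E$ is semistable at $w$. We claim that
\begin{equation}\label{e:two}
\ord_w\Xi\geq\ord_w\omega-2 .
\end{equation}
Let $\pi$ be a uniformizer of $\cO_w$ and let $R'$ be the integral closure of $R_w$ in $L(D)$. Since $R_w$ is essentially of finite type over $k_0$, the ring $R'$ is a semi-local Dedekind domain, finite and flat over $R_w$. Call a form on $L(D)$ integral if it is in the image of $\Omega^\bullet_{R'/\cO_w}$. This can be checked at each maximal ideal of $R'$.

At a maximal ideal with uniformizer $\varpi$, write $f=u\varpi^n$ with $u$ a unit. Then
$$\pi\dlog f=\pi u^{-1}du+n(\pi/\varpi)\,d\varpi ,$$
so $\pi\dlog f$ is integral.

Let $\mathcal E/\cO_w$ be the minimal regular model of $E$. A N\'eron differential $\omega_0$ generates its relative dualizing sheaf. On the smooth locus, this sheaf is $\Omega^1_{\mathcal E/\cO_w}$. At a node, given \'etale locally by $yz=\pi$, it is generated by $dy/y$, and $\pi\,dy/y=z\,dy$. Thus $\pi\omega_0$ lies in the image of $\Omega^1_{\mathcal E/\cO_w}$. By properness, the map $\Spec L(D)\to E$ extends to $\Spec R'\to\mathcal E$. Hence the pull-back of $\pi\omega_0$ is integral.

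It follows that $\pi^2\dlog f\wedge\omega_0$ is integral. By \eqref{e:trace}, its trace lies in $\Omega^2_{R_w/\cO_w}$. This proves \eqref{e:two}.

In general, choose a finite extension $L'/L$ over which $D$ and $f$ are defined and $E$ is semistable. Let $w'$ be a place of $L'$ over $w$, with ramification index $e$. Applying \eqref{e:two} at $w'$ and dividing by $e$, we get
$$\ord_w\Xi\geq\ord_w\omega-2/e .$$
By enlarging $L'$ we can make $e$ as large as we like.
\end{proof}

\section{Elliptic pencils}\label{s:glob}

\subsection{The product formula}\label{su:prod}
Let $k_0$, $A$, $S$ and $E$ be as in Proposition \ref{p:gen}, and let $d\geq24$ be the degree of $j_A\in k_0(x)$. By spreading out and specializing, an extension of algebraically closed ground fields induces an injection on $\CH^2/p$ (see also \cite{lec86}). So we may assume that $k$ is the algebraic closure of $k_0(j_E)$. The curve $E$ is ordinary, and we fix $\omega$ as in \eqref{e:omega}.

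For $t\in k\setminus k_0$, let $A_t/k$ be the base change of $A$ along $x\mapsto t$. A differential $\eta$ of $A$ gives a differential $\eta_t$ of $A_t$. Write
$$\dv(x-t)=S_t-P$$
on $S_k$, where $P$ is the polar divisor of $x$, which is defined over $k_0$. No component of $S_t$ is defined over $k_0$, so the generic points of $S_t$ lie over the generic point of $S$. The total ring of fractions of $S_t$ is therefore
\begin{equation}\label{e:st}
k_0(S)\otimes_{k_0(x),\,x\mapsto t}k .
\end{equation}
By the separability assumption, this is a finite \'etale algebra over $k(A_t)$. Hence $S_t$ is reduced, and each of its components has a separable dominant rational map to $A_t$.

Call $t$ \emph{admissible} if there is an isogeny $\varphi_t:A_t\to E$ of degree prime to $p$, and fix one such isogeny. Let $\Gamma_t$ be the sum, over the components $C$ of $S_t$, of the closures in $S_k\times E$ of the graphs of $C\dashrightarrow A_t\to E$. Each graph is birational to $C$, so
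\begin{equation}\label{e:rc}
r_C(\Gamma_t)=\begin{cases}(\varphi_t^*\omega)|_C\neq0,&\text{if } C\subset S_t;\\ 0,&\text{otherwise}.\end{cases}
\end{equation}

\begin{subproposition}\label{p:height}
Let $t$ and $t'$ be admissible. If $\Gamma_t$ and $\Gamma_{t'}$ have the same class in $\CH^2(S_k\times E)/p$, then $k_0(t)=k_0(t')$.
\end{subproposition}
\begin{proof}
We may assume $t\neq t'$, so that $S_t$ and $S_{t'}$ have no common component. Write
$$\Gamma_t-\Gamma_{t'}=pY+\sum_i\dv f_i,\qquad f_i\in k(D_i)^*,$$
and put $\Xi=\sum_i\Xi(D_i,f_i)$. By Lemma \ref{l:res} and \eqref{e:rc}, the form $\Xi$ is regular away from $S_t\cup S_{t'}$. It has simple poles along $S_t$ and $S_{t'}$, with residues $\varphi_t^*\omega$ and $-\varphi_{t'}^*\omega$. Thus
$$\Theta:=(x-t)(x-t')\,\Xi$$
is a non-zero element of $k\otimes_{k_0}V$, where $V=\coh^0(S,\Omega^2_S(2P))$.

Choose a finite extension $L$ of $k_0(j_E)$ that contains $t$ and $t'$, and over which $E$, $\omega$, $\varphi_t$, $\varphi_{t'}$ and all $\Xi(D_i,f_i)$ are defined. Degrees are taken in $L$. By \eqref{e:height} and \eqref{e:isog},
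\begin{equation}\label{e:deg}
12\sum_w\ord_w\omega=d\cdot\deg t=d\cdot\deg t' .
\end{equation}
By \eqref{e:gauss}, $\ord_w(x-t)=-m_w(t)$. Hence Lemma \ref{l:int} gives
\begin{equation}\label{e:loc}
\ord_w\Theta\geq\ord_w\omega-m_w(t)-m_w(t').
\end{equation}
Let $c\in L$ be a non-zero coordinate of $\Theta$ in a basis of $V$. Then $\ord_w c\geq\ord_w\Theta$ at every $w$. Summing over $w$ and using \eqref{e:deg} and \eqref{e:loc}, we obtain
$$0=\sum_w\ord_w c\ \geq\ \sum_w\ord_w\Theta\ \geq\ \Bigl(\frac d{12}-2\Bigr)\deg t\ \geq\ 0 .$$
Therefore $d=24$, and all the local inequalities are equalities:
\begin{equation}\label{e:c}
\ord_w c=\ord_w\Theta=\ord_w\omega-m_w(t)-m_w(t').
\end{equation}
In particular, the coordinates of $\Theta/c$ have no poles, so $\Theta/c\in V$.

Let $\eta'$ be a non-zero invariant differential of $A$. Then $dx\wedge\eta'$ is a well-defined rational $2$-form on $S$, and it is non-zero by separability. Write $\Theta/c=a\,dx\wedge\eta'$ with $a\in k_0(S)^*$. The residue of $\Xi$ along $S_t$ is $ca\,\eta'_t/(t-t')$. It also equals $\varphi_t^*\omega$, which is a scalar multiple of $\eta'_t$. So $a\otimes1$ lies in the subring $1\otimes k$ of \eqref{e:st}, and this forces $a\in k_0(x)$. Put $\eta=a\eta'$, again an invariant differential of $A$. The two residue conditions become
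$$c\,\eta_t=(t-t')\,\varphi_t^*\omega,\qquad c\,\eta_{t'}=(t-t')\,\varphi_{t'}^*\omega .$$

For $b\in\PP^1(k_0)$, put $\mu_b=\ord_b\eta$. By \eqref{e:height}, $\sum_b\mu_b=2$. We take orders in the last two equations and use \eqref{e:isog} and \eqref{e:c}. This gives, at every $w$,
\begin{equation}\label{e:delta}
e_w(t)\,\mu_{t(w)}=\delta_w=e_w(t')\,\mu_{t'(w)},
\end{equation}
where
$$\delta_w=\ord_w(t-t')+m_w(t)+m_w(t').$$
The number $\delta_w$ is the intersection multiplicity of the sections $t$ and $t'$ of $\PP^1_{\cO_w}$. So it is non-zero only if $t(w)=t'(w)$, and it does not depend on the choice of coordinate on $\PP^1_{k_0}$.

Suppose $\mu_b\neq0$. If either $t(w)$ or $t'(w)$ equals $b$, then \eqref{e:delta} shows that both do, and that $e_w(t)=e_w(t')$. In other words, the divisors $t^*(b)$ and $t'^*(b)$ are equal.

If there are at least two such $b$, move two of them to $0$ and $\infty$. Then $t$ and $t'$ have the same divisor, so $t'/t\in k_0$. If there is only one, move it to $\infty$. Then $\mu_\infty=2$, so $\delta_w=2m_w(t)=2m_w(t')$. Hence $\ord_w(t-t')=0$ for all $w$, and $t-t'\in k_0$. In both cases $k_0(t)=k_0(t')$.
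\end{proof}

\begin{proof}[Proof of Proposition \ref{p:gen}]
Choose a prime $\ell>d$ different from $p$, and cyclic subgroups $G_1\subset G_2\subset\cdots$ of $E(k)$ with $|G_n|=\ell^n$. The $j$-invariant $j_n$ of $E/G_n$ is transcendental over $k_0$. Choose $t_n\in k$ with $j_A(t_n)=j_n$. Then $A_{t_n}\simeq E/G_n$, so $t_n$ is admissible.

Let $n<m$. There is a cyclic isogeny $E/G_n\to E/G_m$ of degree $\ell^{m-n}$. By Igusa \cite{igu59}, the modular equation of level prime to $p$ remains absolutely irreducible in characteristic $p$. Hence
$$[k_0(j_n,j_m):k_0(j_n)]=(\ell+1)\ell^{m-n-1}>d=[k_0(t_n):k_0(j_n)].$$
Thus $j_m$ lies in $k_0(t_m)$ but not in $k_0(t_n)$. By Proposition \ref{p:height}, the cycles $\Gamma_{t_n}$ are pairwise distinct in $\CH^2(S_k\times E)/p$.
\end{proof}

\subsection{A rational elliptic surface}\label{su:rat}
We need a rational elliptic surface $h:R\to\PP^1$ with a section and with semistable fibres. For such a surface, the $j$-invariant has degree $c_2(R)=12$, there are at most $12$ singular fibres, and the relative dualizing sheaf is $h^*\cO(1)$. Let $s$ be the coordinate on the base.

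If $p=2$, take the minimal model of $y^2+suy+y=u^3$. Its singular fibres are three of type $\mathrm I_1$, at $s^3=1$, and one of type $\mathrm I_9$, at $s=\infty$.

If $p$ is odd, let $\rho_1$ and $\rho_2$ be rational functions of degree two with simple zeros and poles. Consider the pencil
\begin{equation}\label{e:pencil}
\rho_1(u)=s\,\rho_2(v)
\end{equation}
of curves of bidegree $(2,2)$ on $\PP^1\times\PP^1$. It has eight distinct base points, and we let $R$ be their blow-up. The fibres at $s=0$ and $s=\infty$ are cycles of four lines. Any other fibre is a fibre product of two tame double covers of $\PP^1$. It is singular only where both covers ramify, and there it has a node.

\subsection{Ordinary threefolds}\label{su:ord}
We now apply Proposition \ref{p:gen} with $d=24$.

\begin{proof}[Proof of Proposition \ref{p:ord}]
For (a), let $k_0$ be the algebraic closure of $\F_p(j_{E_1},j_{E_2})$ in $k$. Over $k_0$, the curves $E_1$ and $E_2$ have equations $y_1^2=\rho_1(u)$ and $y_2^2=\rho_2(v)$, with $\rho_1,\rho_2$ as in \S\ref{su:rat}. Put $x=y_1/y_2$. Then $k_0(u,v,x)$ is the function field of the elliptic curve $A/k_0(x)$ obtained from \eqref{e:pencil} by setting $s=x^2$. We have $\deg j_A=24$, and $k_0(E_1\times E_2)$ is a separable quadratic extension of $k_0(u,v,x)$. So Proposition \ref{p:gen} applies.

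For (b), choose $E/k$ with $j_E\notin\bar\F_p$. If $p$ is odd, let $S$ be a product of two ordinary elliptic curves over $\bar\F_p$. If $p=2$, let $S$ be the minimal elliptic surface with generic fibre
$$A:\ y^2+xuy+(x^6+1)y=u^3,\qquad j_A=\frac{x^{12}}{(x^6+1)^3(x^6+x^3+1)}.$$
This curve is semistable everywhere and $\deg j_A=24$, so $S$ is a K3 surface. Put $z=xu+x^6+1$. The regular $2$-form
$$\frac{dx\wedge du}{z}=\dlog x\wedge\dlog z$$
is fixed by the Cartier operator, so $S$ is ordinary.

In both cases, $X=S_k\times E$ is a product of ordinary varieties, and hence is ordinary \cite{ill90}. It follows that $\coh^2_{\text{\'et}}(X,\Omega^2_{\log})\otimes k\simeq\coh^2(X,\Omega^2_X)$ \cite[\S7]{bk86}, so $\coh^4(X,\Z/p(2))$ is finite. Since $\CH^2(X)/p$ is infinite by (a) or by Proposition \ref{p:gen}, the cycle map has infinite kernel.

Finally, $\CH^2(X)/p=\coh^2_{\mathrm{Zar}}(X,\Omega^2_{\log})$ by \cite{gs88b}. The Leray spectral sequence from the \'etale to the Zariski topology therefore gives an exact sequence
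$$\coh^3_{\mathrm{nr}}(X,\Z/p(2))\longrightarrow\CH^2(X)/p\longrightarrow\coh^4(X,\Z/p(2)),$$
and its first term must be infinite.
\end{proof}

\subsection{The Frobenius base change}\label{su:frob}
Take $h:R\to\PP^1$ over $\bar\F_p$ as in \S\ref{su:rat}, and let $\Sigma\subset\PP^1$ be the set of points with singular fibre. Fix a power $q>12$ of $p$. Let $\Sigma'$ be the reduced preimage of $\Sigma$ under $x\mapsto s=x^q$, so that $|\Sigma'|=|\Sigma|<q$.

Let $S$ be a projective resolution of the base change of $R$ along this map, chosen to be an isomorphism over $\PP^1\setminus\Sigma'$. Denote the projections by $\sigma:S\to R$ and $f:S\to\PP^1$. From now on we extend scalars to $k$, and we write $S_t=f^{-1}(t)$.

\begin{lemma}\label{l:zero}
For every field $F\supset k$, the classes of degree zero in $\CH_0(S_F)$ are killed by $q$.
\end{lemma}
\begin{proof}
The field $k(S)=k(R)(s^{1/q})$ has degree $q$ over $k(R)$. It lies in $k(R)^{1/q}$, which is a rational function field of degree $q^2$ over $k(R)$. So there is a morphism $\nu:S'\to S$ of degree $q$ from a smooth projective rational surface. If $z$ has degree zero, then $\nu^*z=0$, and hence $qz=\nu_*\nu^*z=0$.
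\end{proof}

\begin{lemma}\label{l:forms}
Put $W=\coh^0(\PP^1,\cO(q-|\Sigma|))$. There is a linear map
$$W\longrightarrow\coh^0(S,\Omega^1_S),\qquad a\mapsto\eta(a),$$
such that for each $t\in\PP^1(k)\setminus\Sigma'$, the pull-back of $\eta(a)$ to $S_t$ is zero if and only if $a(t)=0$.
\end{lemma}
\begin{proof}
Since $h$ is semistable, we have the exact sequence
$$0\longrightarrow h^*\Omega^1_{\PP^1}(\log\Sigma)\longrightarrow\Omega^1_R(\log h^{-1}\Sigma)\longrightarrow h^*\cO(1)\longrightarrow0 .$$
The pull-back by $\sigma$ of a logarithmic form has at most simple poles, and these lie over $\Sigma'$. So pulling back defines a map
$$\sigma^*\Omega^1_R(\log h^{-1}\Sigma)\longrightarrow\Omega^1_S(f^*\Sigma').$$
Since $d(x^q)=0$, this map kills the forms coming from the base. It therefore factors through $\sigma^*h^*\cO(1)=f^*\cO(q)$, and we obtain
$$f^*\bigl(\cO(q)(-\Sigma')\bigr)\longrightarrow\Omega^1_S .$$
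Over $\PP^1\setminus\Sigma'$, its composite with $\Omega^1_S\to\Omega^1_{S/\PP^1}$ is the base change isomorphism for relative differentials. Taking global sections proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:tors}]
Put $X=S\times E$ and fix a non-zero $\chi\in\coh^1(E,\cO_E)$. Each $a\in W$ gives a class $\eta(a)\cup\chi\in\coh^1(X,\Omega^1_X)$. Pairing these classes with the cycle class $\CH^2(X)\to\coh^2(X,\Omega^2_X)$ (see \cite{cr11}) defines a homomorphism to the dual space of $W$,
$$\iota:\CH^2(X)/p\longrightarrow W^\vee .$$
For an integral curve $Z$ with normalization $\tilde Z$, the value $\iota(Z)(a)$ is the image of $\eta(a)\cup\chi$ in $\coh^1(\tilde Z,\Omega^1_{\tilde Z})=k$. In particular, $\iota$ vanishes on every curve that is contracted by one of the two projections.

Let $T$ be the set of $t\in\PP^1(k)\setminus\Sigma'$ for which there is an isogeny $\psi_t:E\to S_t$ of degree prime to $p$. We check that $T$ is infinite. As $E$ is ordinary, $\End(E)$ is $\Z$ or an imaginary quadratic order, and infinitely many primes $\ell\neq p$ remain prime in it. For each of them choose a subgroup $G_\ell\subset E$ of order $\ell$. The curves $E/G_\ell$ are pairwise non-isomorphic, because $E$ has no endomorphism of degree $\ell\ell'$ for two distinct such primes. Each of them occurs as some $S_t$, since the $j$-invariant of $f$ is not constant.

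For $t\in T$, let $\Gamma_t=\{(\psi_t(e),e)\mid e\in E\}$. The map $\psi_t$ is \'etale. By Serre duality on $E$ and Lemma \ref{l:forms}, the kernel of $\iota(\Gamma_t)$ is $\{a\in W\mid a(t)=0\}$. Since $q-|\Sigma|\geq1$, this kernel determines $t$. Hence the elements $\iota(\Gamma_t)$, $t\in T$, are pairwise distinct.

It remains to replace $\Gamma_t$ by a torsion class. Let $B\subset\CH^2(X)$ be the image of $\Pic(S)\otimes\Pic^0(E)$, which is a divisible group. Fix $o\in S(k)$ and put
$$z_t=\Gamma_t-\{o\}\times E-S_t\times\{0\}.$$
The restriction of $z_t$ to $S_{k(E)}$ has degree zero, so it is killed by $q$ by Lemma \ref{l:zero}. The localization sequence then gives
$$qz_t=\sum_iD_i\times\{e_i\}$$
with $D_i\in\Pic(S)$ and $e_i\in E(k)$. The push-forward of $z_t$ to $S$ is zero, so $\sum_iD_i=0$. This shows that $qz_t\in B$. Choose $b_t\in B$ with $qb_t=qz_t$. Then $z_t-b_t$ is killed by $q$, and $\iota(z_t-b_t)=\iota(\Gamma_t)$. Thus $\CH^2(X)[q]$ has infinite image in $\CH^2(X)/p$.

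Torsion classes are trivial in rational cohomology. Algebraically trivial classes form a divisible group, so they vanish in $\CH^2(X)/p$. Hence $\CH^2(X)[q]$ also has infinite image in $\Griff^2(X)$. An infinite abelian group killed by a power of $p$ has infinite $p$-torsion, and this gives the remaining assertions.
\end{proof}

\end{document}
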